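\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{notation}{Notation}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}

\title{Efimov's geometric and radial laws for three bosons with short-range interactions near a zero-energy resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Efimov's radial law for three identical bosons in $\R^{3}$ with a short-range pair potential, which need not be radial or of one sign. In particular, at a zero-energy resonance the ratio of consecutive eigenvalues tends to $e^{2\pi/s_{0}}\approx 515$. The proof adapts the scheme used in \cite{AM} for the uniqueness of ground states. We isolate the resonant direction of a perturbed resolvent, estimate the other directions uniformly, and count the roots of the remaining scalar equation (see Proposition \ref{P:scalar}).
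\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the Hamiltonian of three identical bosons in $\R^{3}$,
\begin{equation}\label{ham}
-\frac12\sum_{j=1}^{3}\Delta_{x_{j}}+\lambda\sum_{i<j}V(x_{i}-x_{j}),
\end{equation}
where $\lambda$ is close to $1$ and $-\Delta+V$ has a resonance at zero energy.

Efimov \cite{E1,E2} predicted that for $\lambda=1$ there are infinitely many bound states, and that their energies approach a geometric sequence with a universal ratio. This is the \emph{geometric law}. More generally, his \emph{radial law} describes the weakly bound states for $\lambda$ near $1$ through one universal function and one parameter depending on $V$. See \cite{BH} for the physics and \cite{AHW} for an early mathematical discussion of universality. We know of no proof of either law for short-range potentials, and our aim is to prove both.

The statement requires some symbols and terminology.

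\begin{notation}
\begin{enumerate}
\item
We remove the center of mass and put $x:=x_{1}-x_{2}$, $y:=(2x_{3}-x_{1}-x_{2})/\sqrt3$ and $H_{0}:=-\Delta_{x}-\Delta_{y}$. The cyclic permutation of the particles acts by
\[
(\mathcal{P}\psi)(x,y):=\psi\big(-\tfrac12x-\tfrac{\sqrt3}{2}y,\ \tfrac{\sqrt3}{2}x-\tfrac12y\big).
\]
The bosonic space consists of the $\mathcal{P}$-invariant functions in $L^{2}(\R^{6})$ which are even in $x$.
\item
The number $s_{0}\approx1.00624$ is the positive zero (see Lemma \ref{L:symbol}) of
\begin{equation}\label{symbol}
\fa(s):=1-\frac{8}{\sqrt3}\,\frac{\sinh(\pi s/6)}{s\cosh(\pi s/2)}.
\end{equation}
\end{enumerate}
\end{notation}

\begin{definition}
\begin{enumerate}
\item
An even measurable function $V\colon\R^{3}\to\R$ is called \emph{resonant} if $|V(x)|\le C(1+|x|)^{-3-3\delta}$ for some $0<\delta\le\frac12$, if $-\Delta+V\ge0$, and if $(-\Delta+V)\psi_{*}=0$ has a bounded real solution with $|x|\psi_{*}(x)\to1$ as $|x|\to\infty$.
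\item
We put $c_{V}:=\|\nabla\psi_{*}\|_{L^{2}}^{2}/4\pi$ and write $\lambda^{-1}=1-\alpha/c_{V}$. Then \eqref{ham} becomes the operator
\[
H(\alpha):=H_{0}+\lambda(1+\mathcal{P}+\mathcal{P}^{2})V(x)
\]
on the bosonic space.
\item
For $\frac{\pi}{4}<\gamma\le\pi$, we let $\Sigma(\gamma)$ be the set of $\rho\in(0,c_{V})$ such that $-(\rho\sin\gamma)^{2}$ is an eigenvalue of $H(\rho\cos\gamma)$.
\end{enumerate}
\end{definition}

To leading order, $\alpha$ is the inverse scattering length of $\lambda V$ (see Remark \ref{R:length}). Thus $\Sigma(\gamma)$ records the bound states of energy $-\kappa^{2}$ on a ray in Efimov's $(\alpha,\kappa)$-plane. The ray $\gamma=\frac{\pi}{4}$ corresponds to the two-body threshold.

The existence of infinitely many bound states was proved by Yafaev \cite{Y} (see also \cite{OS}). The closest earlier result that we know is the following; it is not used below.

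\begin{proposition}[Sobolev \cite{S}; see also Tamura \cite{T}]\label{P:known}
Let $V\le0$ be resonant and $\lambda=1$. Let $N(E)$ be the number of eigenvalues below $E<0$ of \eqref{ham} on $L^{2}(\R^{6})$. Then $N(E)/|\log|E||$ has a positive limit as $E\to0$, which is independent of $V$.
\end{proposition}

This determines the $n$-th eigenvalue only up to a factor $e^{o(n)}$. Our main result reads as follows.

\begin{theorem}\label{T:main}
There is a function $\Theta\colon(\frac{\pi}{4},\pi]\to\R$, with $\Theta(\frac{\pi}{2})=s_{0}\log2$, which has the following property. For any resonant $V$ there exist $\theta_{V}\in\R$ and $c>0$ such that, for every $\frac{\pi}{4}<\gamma\le\pi$, the sufficiently small elements of $\Sigma(\gamma)$ form a sequence $\{\rho_{n}\}_{n\ge n_{*}}$ with
\begin{equation}\label{law}
\rho_{n}=\exp\Big(\frac{\Theta(\gamma)-\theta_{V}-\pi n}{s_{0}}\Big)\big(1+O(e^{-cn})\big).
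\end{equation}
The corresponding eigenvalues are simple.
\end{theorem}

The cases $\gamma=\frac{\pi}{2}$ and $\gamma=\pi$ give:

\begin{corollary}
Let $V$ be resonant, and put $\kappa_{*}:=2e^{-\theta_{V}/s_{0}}$.
\begin{enumerate}
\item
The negative eigenvalues of $H(0)$ near zero are simple and form a sequence $E_{n}=-\kappa_{*}^{2}e^{-2\pi n/s_{0}}(1+O(e^{-cn}))$.
\item
The small $\alpha<0$ for which zero is an eigenvalue of $H(\alpha)$ form a sequence with $\alpha_{n}/\alpha_{n+1}\to e^{\pi/s_{0}}\approx22.7$. Moreover, $|E_{n}|^{1/2}/|\alpha_{n}|$ tends to the universal constant $2e^{-\Theta(\pi)/s_{0}}$.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}
\item
No spectral assumption is made on the three-body operator; zero may be an eigenvalue of $H(0)$. The integer $n_{*}$ and the implicit constant in \eqref{law} depend on $V$ and $\gamma$. We do not treat the endpoint $\gamma=\frac{\pi}{4}$ or unequal masses.
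\item
The function $\Theta$ is a phase of the equation of Skorniakov and Ter-Martirosian \cite{STM} (see Lemma \ref{L:IR}). The need for such a phase was recognized by Danilov \cite{D}. Geometric sequences of eigenvalues are known for models with zero-range pair interactions \cite{MF,FFT}, and the universal constants of the zero-range theory are computed in \cite{GME}.
\item
Akahori and Murata \cite{AM}, following Coles and Gustafson \cite{CG} and Jensen and Kato \cite{JK}, exploit the fact that $\{1+(-\Delta+s)^{-1}V\}^{-1}$ is singular in only one direction as $s\to0$. After rescaling, they solve uniquely in the other directions and are left with a scalar equation for the frequency. Here the singular direction occurs once for each small momentum of the third particle, so we split twice. The first splitting leads to a convolution equation, as in \cite{Y,S}. The second reduces the whole problem to one scalar equation, and its use of weighted spaces is modeled on the analysis of cylindrical ends \cite{LM}.
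\end{enumerate}
\end{remark}

Theorem \ref{T:main} is proved in Section \ref{S:law}.

\section{Preliminaries}

From now on $V$ and $\gamma$ are fixed. Implicit constants may depend on them and on exponents, but never on $\rho$. The following list fixes our notation and records some elementary facts.

\begin{enumerate}
\item
We fix $0<\mu<\delta/4$ so small that
\begin{equation}\label{mu}
\frac{4}{3\sqrt3\,\pi}\int_{\R}\frac{\cosh((1+2\mu)t)}{\cosh^{2}t}\,dt<1 .
\end{equation}
This is possible since the left-hand side equals $\frac{4}{3\sqrt3}$ for $\mu=0$.

\item
Let $\fh$ be the space of even functions in $L^{2}(\R^{3})$. The bracket $\langle\cdot,\cdot\rangle$ is the \emph{bilinear} integral pairing, and $(f_{1}\otimes f_{2})f:=\langle f_{2},f\rangle f_{1}$. We write $V=Uv^{2}$ with $v:=|V|^{1/2}$ and $U=\pm1$ even.

A real solution $\psi\in\dot H^{1}$ of $(-\Delta+V)\psi=0$ minimizes the quadratic form, and so does $|\psi|$. By the Harnack inequality, $\psi$ is zero or has a strict sign. Hence these solutions are the multiples of $\psi_{*}=-(-\Delta)^{-1}V\psi_{*}$, which is therefore even. It follows that the kernel of $U+v(-\Delta)^{-1}v$ is spanned by $\varphi:=-Uv\psi_{*}/\sqrt{4\pi}$, and
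\begin{equation}\label{phi}
\langle v,\varphi\rangle=\sqrt{4\pi},\qquad\langle\varphi,U\varphi\rangle=-c_{V}.
\end{equation}
The operator $\Pi:=(4\pi)^{-1/2}v\otimes\varphi$ is a projection onto $\C v$.

\item
We allow $\rho$ to be zero or to lie in a sector $\mathcal{S}:=\{0<|\rho|<\rho_{*},\ |\arg\rho|<\vartheta\}$, where $\rho_{*},\vartheta>0$ are decreased when necessary. For $q,q'\in\R^{3}$ we put
\begin{gather*}
\alpha:=\rho\cos\gamma,\qquad\kappa:=\rho\sin\gamma,\qquad k=k(q):=\sqrt{|q|^{2}+\kappa^{2}},\\
Q_{\rho}(q,q'):=|q|^{2}+|q'|^{2}+q\cdot q'+\tfrac34\kappa^{2}.
\end{gather*}
Since $\cos\gamma<\sin\gamma$ and $\vartheta$ is small,
\begin{equation}\label{lower}
|k-\alpha|\sim|q|+|\rho|,\qquad|Q_{\rho}|\sim|q|^{2}+|q'|^{2}+|\kappa|^{2}.
\end{equation}

\item
Put $\B:=\{|q|\le1\}$ and $w(q):=\min\{|q|,1\}$. The space $X_{\nu}$ consists of the functions $g\colon\R^{3}\to\fh$ with
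\[
\|g\|_{\nu}^{2}:=\int_{\R^{3}}w(q)^{2\nu-1}\|g(q)\|_{\fh}^{2}\,dq<\infty .
\]
These spaces increase with $\nu$, and $X_{1/2}=L^{2}$. The dual of $X_{\nu}$ is $\{f\colon wf\in X_{-\nu}\}$. We define $\dot X_{\nu}$ in the same way with $|q|$ in place of $w$. A scalar function $g$ is identified with $gv$.

\item
Let $q$ be the Fourier variable of $y$, and put $Jf:=(1+\mathcal{P}+\mathcal{P}^{2})(vf)$. On functions even in $x$, the Birman--Schwinger operator is
\[
B_{\rho}:=\lambda^{-1}U+v(H_{0}+\kappa^{2})^{-1}J=M_{\rho}+K_{\rho}.
\]
Here $M_{\rho}$ is multiplication by $M_{\rho}(q):=\lambda^{-1}U+v(-\Delta_{x}+k^{2})^{-1}v$, and $K_{\rho}$ has the kernel
\begin{equation}\label{K}
K_{\rho}(q,q')=\frac{1}{2\sqrt3\,\pi^{3}}\,\frac{v_{q+2q'}\otimes v_{2q+q'}}{Q_{\rho}(q,q')},
\qquad v_{p}(x):=v(x)\cos\frac{p\cdot x}{\sqrt3}.
\end{equation}
Indeed, if the rotation defining $\mathcal{P}$ sends $(p,q)$ to $(p',q')$, then $p=(q+2q')/\sqrt3$, $p'=-(2q+q')/\sqrt3$, $dp=(2/\sqrt3)^{3}dq'$ and $|p|^{2}+|q|^{2}+\kappa^{2}=\frac43Q_{\rho}$. The term with $\mathcal{P}^{2}$ is the reflection in $x$ of the term with $\mathcal{P}$.

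Both $M_{\rho}$ and $K_{\rho}$ are symmetric, and they are real when $\rho$ is real. The decay of $V$ gives $\|v_{p}-v_{p'}\|_{\fh}\lesssim|p-p'|^{\delta}$.

\item
We let $S_{\rho}$ be the integral operator with kernel
\[
S_{\rho}(q,q'):=\frac{2}{\sqrt3\,\pi^{2}}\,\frac{\Pi}{Q_{\rho}(q,q')\,(k(q')-\alpha)} .
\]
It is defined for all $\rho>0$, and the dilation $g\mapsto\rho^{-1}g(\cdot/\rho)$ conjugates $S_{1}$ to $S_{\rho}$. This dilation multiplies the norm of $\dot X_{\nu}$ by $\rho^{\nu}$. On scalar functions, $S_{\rho}$ is independent of $V$.

\item
By \emph{logarithmic variables} we mean $t:=\log|q|$ and $\phi:=|q|g$. They turn $\dot X_{\nu}$ into $e^{-\nu t}L^{2}(\R\times S^{2};\fh)$, and the kernel
\[
m(q,q'):=\frac{1}{(|q|^{2}+|q'|^{2})|q'|}
\]
into $\{2\cosh(t-t')\}^{-1}$. Hence $m$ is bounded on $\dot X_{\nu}$ for $|\nu|<1$.

We write $\hat\phi(s):=\int e^{-ist}\phi\,dt$. The Paley--Wiener theorem states that $e^{\nu t}\phi\in L^{2}$ for all $\nu_{1}\le\nu\le\nu_{2}$ if and only if $\hat\phi$ is holomorphic in $\nu_{1}<\Im s<\nu_{2}$ with bounded $L^{2}$-norms on horizontal lines.

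\item
We put $\Omega_{\theta}(q):=|q|^{-1}\sin(s_{0}\log|q|+\theta)$, and let $\mathcal{E}$ be the two-dimensional span of these functions.
\end{enumerate}

We close this section with the basic properties of $S_{0}$.

\begin{lemma}\label{L:bulk}
\begin{enumerate}
\item
In logarithmic variables, $1-S_{0}$ acts on radial scalar functions as the Fourier multiplier $\fa$. In particular, $S_{0}\Omega_{\theta}=\Omega_{\theta}$. On scalar functions with vanishing spherical means, $S_{0}$ has norm less than $1$ in $\dot X_{\nu}$ for $|\nu|\le1+2\mu$.
\item
Let $0<|\nu|,|\nu'|<1$, $g\in\dot X_{\nu}$ and $(1-S_{0})g\in\dot X_{\nu'}$. Then $g\in\dot X_{\nu'}+\mathcal{E}$. If $\nu\nu'>0$, then $g\in\dot X_{\nu'}$.
\item
The operators $1-\ind_{\B}S_{0}\ind_{\B}$ and $1-\ind_{\B^{c}}S_{0}\ind_{\B^{c}}$ are Fredholm on $\dot X_{\mu}$, with index in $\{1,-1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:bulk}]
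Since $S_{0}$ vanishes on $\ker\Pi$, it suffices to consider scalar functions. In logarithmic variables the kernel of $S_{0}$ is $\frac{2}{\sqrt3\pi^{2}}\{2\cosh(t-t')+c\}^{-1}$, where $c$ is the cosine of the angle between $q$ and $q'$. The claim on radial functions is then \eqref{G}. On functions with vanishing spherical means we may subtract the value of the kernel at $c=0$. The norm bound follows from \eqref{angle}, \eqref{mu} and the Schur test.

For these functions the second claim follows from the Neumann series. For the radial part we divide by $\fa$ and shift the line $\Im s=\nu$ to $\Im s=\nu'$. By Lemma \ref{L:symbol}, the only possible residues are at $\pm s_{0}$.

In the third claim, only the radial part contributes to the index. It is a Wiener--Hopf operator with integrable kernel and nonvanishing symbol $\fa(\cdot+i\mu)$. By Krein's theorem \cite{K}, such an operator is Fredholm, and its index is, up to sign, the winding number of the symbol. By Lemma \ref{L:symbol}, $\fa$ has winding number zero on $\Im s=2$, and it has one pole and no zero in $\mu\le\Im s\le2$. Hence the winding number on $\Im s=\mu$ is $\pm1$.
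\end{proof}

\section{Uniform estimates for perturbed resolvents}

We shall see that $M_{\rho}(q)$ is invertible unless $\rho$ and $q$ both vanish. Put
\[
T_{\rho}:=-K_{\rho}M_{\rho}^{-1},\qquad R_{\rho}:=T_{\rho}-\ind_{\B}S_{\rho}\ind_{\B},
\]
so that $B_{\rho}=(1-T_{\rho})M_{\rho}$. The next proposition says that $T_{\rho}$ is close to $T_{0}$ for $|q|\gg|\rho|$ and close to $S_{\rho}$ for $|q|\ll1$.

\begin{proposition}\label{P:est}
Let $|\nu|,|\nu'|<1$ and $\rho\in\mathcal{S}\cup\{0\}$. Then $T_{\rho}$ and $S_{\rho}$ are uniformly bounded on $X_{\nu}$ and $\dot X_{\nu}$, respectively, and $R_{\rho}$ is compact on $X_{\nu}$. For $\rho\in\mathcal{S}$, the operator $T_{\rho}$ is compact and depends holomorphically on $\rho$. Furthermore,
\begin{align}
\label{e1}
\|K_{\rho}f\|_{\nu}&\lesssim\|wf\|_{\nu},\\
\label{e2}
\|(K_{\rho}-K_{0})f\|_{\nu}&\lesssim|\rho|^{1+\mu}\|w^{-\mu}f\|_{\nu},\\
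\label{e3}
\|(T_{\rho}-T_{0})g\|_{\nu}&\lesssim\|\min\{1,|\rho|/w\}g\|_{\nu},\\
\label{e4}
\|(S_{\rho}-S_{0})g\|_{\dot X_{\nu}}&\lesssim\|\min\{1,|\rho|/|q|\}g\|_{\dot X_{\nu}},\\
\label{e5}
\|R_{\rho}g\|_{\nu'}&\lesssim\|g\|_{\nu}\quad\mbox{if $\nu'\ge\nu-\delta$},\\
\label{e6}
\|(R_{\rho}-R_{0})g\|_{\mu}&\lesssim|\rho|^{\delta/2}\|g\|_{\mu}.
\end{align}
If $\chi$ is a bounded function of $\log w$ with Lipschitz constant $L$, then the commutator $[T_{\rho},\chi]$ has norm $O(L)$ on $X_{\nu}$.
\end{proposition}

\subsection{The two-body resolvent}

The following lemma is our counterpart of Proposition 3.1 of \cite{AM}. Expansions of this kind go back to \cite{JK,KS}.

\begin{lemma}\label{L:two}
For $\rho\in\mathcal{S}\cup\{0\}$ and $q\ne0$,
\begin{align}
\label{m1}
\|M_{\rho}(q)^{-1}\|&\lesssim(w(q)+|\rho|)^{-1},\\
\label{m2}
\Big\|M_{\rho}(q)^{-1}+\frac{\varphi\otimes\varphi}{k-\alpha}\Big\|&\lesssim w(q)^{\delta-1},\\
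\label{m3}
\|M_{\rho}(q)-M_{0}(q)\|&\lesssim|\alpha|+\min\{|\rho|,|\rho|^{2}/|q|\}.
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:two}]
The kernel of $(-\Delta+k^{2})^{-1}$ is $e^{-k|x-x'|}/(4\pi|x-x'|)$. Since $(1+|x|)^{2\delta}V\in L^{1}$, the operator $v(-\Delta+k^{2})^{-1}v$ is Lipschitz in $\Re k\ge0$ in the Hilbert--Schmidt norm, which gives \eqref{m3}. In the same way,
\[
M_{\rho}(q)=U+v(-\Delta)^{-1}v-\frac{\alpha}{c_{V}}U-\frac{k}{4\pi}v\otimes v+O(|k|^{1+\delta}).
\]
Let $r:=|q|+|\rho|$ be small, and write this operator as a matrix on $\C\varphi\oplus\varphi^{\perp}$. Since $U+v(-\Delta)^{-1}v$ is self-adjoint and Fredholm with kernel $\C\varphi$, the block on $\varphi^{\perp}$ has a uniformly bounded inverse. The off-diagonal blocks are $O(r)$, and \eqref{phi} gives $\langle\varphi,M_{\rho}(q)\varphi\rangle=\alpha-k+O(r^{1+\delta})$. As $|k-\alpha|\sim r$, block inversion yields \eqref{m1} and \eqref{m2}.

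For $|q|$ bounded below, $M_{0}(q)$ is uniformly invertible, because $-\Delta+V$ has no negative eigenvalue and $M_{0}(q)\to U$ as $|q|\to\infty$. By \eqref{m3}, the same holds for $M_{\rho}(q)$ when $\rho_{*}$ is small.
\end{proof}

\begin{remark}\label{R:length}
The scattering length of $\lambda V$ is $a=\frac{1}{4\pi}\langle v,\{\lambda^{-1}U+v(-\Delta)^{-1}v\}^{-1}v\rangle$. The above block inversion with $k=0$ shows that $a\alpha\to1$ as $\alpha\to0$.
\end{remark}

\subsection{Proof of Proposition \ref{P:est}}

\begin{proof}[Proof of Proposition \ref{P:est}]
Write $w':=w(q')$. By \eqref{lower} and \eqref{K},
\[
\|K_{\rho}(q,q')\|\lesssim\frac{1}{|q|^{2}+|q'|^{2}},\qquad
\|(K_{\rho}-K_{0})(q,q')\|\lesssim\frac{\min\{1,|\rho|/w'\}^{2}}{|q|^{2}+|q'|^{2}} .
\]
By \eqref{m1}, \eqref{m3} and the resolvent identity,
\[
\|M_{\rho}(q')^{-1}-M_{0}(q')^{-1}\|\lesssim\min\{1,|\rho|/w'\}/w' .
\]
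We split the operators into blocks according to whether $q$ and $q'$ lie in $\B$.

\noindent
{\bf Step 1.}~Let $q,q'\in\B$. The above bounds give
\begin{equation}\label{kern}
\|T_{\rho}(q,q')\|\lesssim\frac{m\,|q'|}{|q'|+|\rho|},\qquad
\|(T_{\rho}-T_{0})(q,q')\|\lesssim m\min\Big\{1,\frac{|\rho|}{|q'|}\Big\}.
\end{equation}
By \eqref{lower}, the kernel of $S_{\rho}$ satisfies \eqref{kern} for all $q,q'$, with no restriction on $|\rho|$. This proves the claims on $S_{\rho}$. By \eqref{phi}, \eqref{m2} and the H\"older continuity of $v_{p}$,
\[
\|R_{\rho}(q,q')\|\lesssim m\,(|q|+|q'|)^{\delta}.
\]
Taking the geometric mean with \eqref{kern}, we also obtain
\[
\|(R_{\rho}-R_{0})(q,q')\|\lesssim|\rho|^{\delta/2}\,m\,(1+|q|/|q'|)^{\delta/2}.
\]
In logarithmic variables $m$ becomes a kernel bounded by $e^{-|t-t'|}$. Young's inequality therefore gives all the stated bounds for this block. The commutator only adds a factor $L|t-t'|$. The values of the kernels have rank at most two, so the same bounds show that this block of $R_{\rho}$ is Hilbert--Schmidt, and so is that of $T_{\rho}$ when $\rho\ne0$.

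\noindent
{\bf Step 2.}~If $|q|\le1<|q'|$, the kernel of $K_{\rho}w^{-1}$ is $O(|q'|^{-2})$. If $|q'|\le1<|q|$, it is $O(|q|^{-2}|q'|^{-1})$. Both kernels are Hilbert--Schmidt from $X_{\nu}$ to $X_{\nu'}$ for all $|\nu|,|\nu'|<1$, even after multiplication by $|\log w-\log w'|$. Since $R_{\rho}=T_{\rho}$ on these blocks, the claims follow from the bounds at the beginning of the proof.

\noindent
{\bf Step 3.}~The remaining block of $K_{\rho}$ is $\ind_{\B^{c}}v(H_{0}+\kappa^{2})^{-1}(\mathcal{P}+\mathcal{P}^{2})v\ind_{\B^{c}}$. Here $w=1$ and $H_{0}\ge1$, so this block is bounded and differs from its value at $\rho=0$ by $O(|\rho|^{2})$. Restricting the resolvent to $H_{0}\le A$ changes it by $O(A^{-1})$ and produces a bounded kernel of compact support. Hence it is compact, and the claims follow for this block too.

Finally, $T_{\rho}$ is holomorphic because it is uniformly bounded and its kernel is holomorphic in $\rho$.
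\end{proof}

\section{The radial law}\label{S:law}

We first rewrite the eigenvalue problem. Since $v\in L^{2}$ and $\int_{\R^{3}}(|p|^{2}+|q|^{2})^{-2}dp\sim|q|^{-1}$, Plancherel's theorem gives
\begin{equation}\label{free}
\|(H_{0}+\kappa^{2})^{-1}Jf\|_{L^{2}(\R^{6})}\lesssim\|f\|_{0}\qquad(\kappa\ge0).
\end{equation}
Let $\rho\in\mathcal{S}$ be real. If $H(\alpha)\psi=-\kappa^{2}\psi$, then $f:=\lambda Uv\psi\in L^{2}$ satisfies $\psi=-(H_{0}+\kappa^{2})^{-1}Jf$ and $B_{\rho}f=0$. For any $f\in L^{2}$ with $B_{\rho}f=0$, the function $g:=M_{\rho}f=-K_{\rho}f$ lies in $X_{-1/2}\subset X_{\mu}$ by \eqref{e1}, and $g=T_{\rho}g$.

Conversely, let $g\in X_{\mu}\subset L^{2}$ satisfy $g=T_{\rho}g$. Since $M_{\rho}^{-1}$ is bounded, $f:=M_{\rho}^{-1}g\in L^{2}$ solves $B_{\rho}f=0$. Hence $g$ and $f$ lie in $X_{-1/2}\subset X_{0}$. By \eqref{free}, $\psi:=-(H_{0}+\kappa^{2})^{-1}Jf$ lies in $H^{2}$, even if $\kappa=0$. It is bosonic and satisfies $f=\lambda Uv\psi$ and $H(\alpha)\psi=-\kappa^{2}\psi$. We conclude that
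\begin{equation}\label{BS}
\dim\ker(H(\alpha)+\kappa^{2})=\dim\ker(1-T_{\rho})|_{X_{\mu}} .
\end{equation}

The right-hand side is governed by a scalar function.

\begin{proposition}\label{P:scalar}
There is a bounded holomorphic function $F$ on $\mathcal{S}$, real for real $\rho$, such that the kernel of $1-T_{\rho}$ in $X_{\mu}$ is one-dimensional if $F(\rho)=0$ and trivial otherwise. For real $\rho\to0$,
\begin{equation}\label{F}
F(\rho)=c_{\gamma}\sin\big(s_{0}\log\rho+\theta_{V}-\Theta(\gamma)\big)+O(\rho^{\mu}).
\end{equation}
Here $c_{\gamma}\ne0$, $\theta_{V}$ is independent of $\gamma$, $\Theta(\gamma)$ is independent of $V$, and $\Theta(\frac{\pi}{2})=s_{0}\log2$.
\end{proposition}

We postpone the proof to Section \ref{S:scalar} and deduce the theorem.

\begin{proof}[Proof of Theorem \ref{T:main}]
The function $F(e^{t})-c_{\gamma}\sin(s_{0}t+\theta_{V}-\Theta(\gamma))$ is bounded and holomorphic in a half-strip around the negative real axis. By Cauchy's estimate, its second derivative is bounded as $t\to-\infty$ along the axis. The function itself tends to zero there by \eqref{F}, and hence so does its first derivative.

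Therefore, for $t$ near $-\infty$, $F(e^{t})$ has exactly one real zero near each zero of the sine, at distance $O(e^{\mu t})$, and no other real zero. By \eqref{BS}, this proves the theorem with $c=\pi\mu/s_{0}$.
\end{proof}

\subsection{The two limiting problems}

The phase $\theta_{V}$ comes from the operator $T_{0}$, which does not depend on $\gamma$.

\begin{lemma}\label{L:UV}
The operator $1-T_{0}$ is Fredholm on $X_{\mu}$. Its kernel has a real basis $g_{0},\dots,g_{N}$, with $N\ge0$, such that the following hold:
\begin{enumerate}
\item
$g_{0}-\ind_{\B}\Omega_{\theta_{V}}\in X_{-\mu}$ for some $\theta_{V}\in\R$.
\item
The functions $f_{j}:=M_{0}^{-1}g_{j}$, $1\le j\le N$, form a basis of the annihilator of the range. They satisfy $B_{0}f_{j}=0$ and $wf_{j}\in X_{-1-2\mu}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:UV}]
{\bf Step 1.}~By Lemma \ref{L:bulk} and the compactness of $R_{0}$, the operator is Fredholm of index $\pm1$. Let $\mathcal{N}_{\nu}$ be its kernel in $X_{\nu}$. An element $f$ of the dual of $X_{\mu}$ annihilates the range if and only if $M_{0}f=-K_{0}f$. By \eqref{e1} and \eqref{m1}, this means that $f=M_{0}^{-1}g$ with $g\in\mathcal{N}_{-\mu}$. Hence the index is $\dim\mathcal{N}_{\mu}-\dim\mathcal{N}_{-\mu}$. This number is nonnegative, so it equals $1$.

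For $g\in\mathcal{N}_{\nu}$, the estimate \eqref{e5} shows that
\begin{equation}\label{cut}
(1-S_{0})\ind_{\B}g=\ind_{\B}R_{0}g-\ind_{\B^{c}}S_{0}\ind_{\B}g
\end{equation}
lies in $\dot X_{\nu'}$ whenever $\nu-\delta\le\nu'\le\nu$ and $\nu'>-1$. By Lemma \ref{L:bulk}, we obtain $\mathcal{N}_{\mu}\subset\ind_{\B}\mathcal{E}+X_{-\mu}$ and, by iteration, $\mathcal{N}_{-\mu}\subset X_{\nu}$ for all $\nu>-1$. We take a real basis $g_{1},\dots,g_{N}$ of $\mathcal{N}_{-\mu}$ and a suitably normalized real $g_{0}\in\mathcal{N}_{\mu}\setminus\mathcal{N}_{-\mu}$.

\noindent
{\bf Step 2.}~It remains to show that $wM_{0}^{-1}g\in X_{-1-2\mu}$ for $g\in\mathcal{N}_{-\mu}$. For $q\in\B$, the kernel of $R_{0}$ has the form $n(q,q')/Q_{0}(q,q')$ with
\[
\|n(0,q')\|\lesssim w(q')^{\delta-1},\qquad\|n(q,q')-n(0,q')\|\lesssim|q|^{\delta}w(q')^{-1}.
\]
Moreover, $|Q_{0}^{-1}-|q'|^{-2}|\lesssim|q'|^{-2}\min\{1,|q|/|q'|\}$. Hence $h:=R_{0}g$ satisfies
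\[
\|h(q)-h(0)\|\lesssim|q|^{\delta/2}\int\frac{w(q')^{\delta/2-1}}{|q'|^{2}}\|g(q')\|\,dq'
\lesssim|q|^{\delta/2}\|g\|_{-1+\delta/4},
\]
and the integral defining $h(0)$ converges for the same reason.

Put $\zeta:=\ind_{\B}\Pi g$. Since $2\mu<\delta/2$, the identity \eqref{cut} now gives
\[
(1-S_{0})\zeta=C\ind_{\B}+\tilde h,\qquad\tilde h\in\dot X_{-1/2}\cap\dot X_{-1-2\mu},
\]
with a constant $C$. The nonradial part of $\zeta$ lies in $\dot X_{-1-2\mu}$ by the Neumann series. In logarithmic variables, $\ind_{\B}$ has Fourier transform $(1-is)^{-1}$. Its pole at $s=-i$ is cancelled by the zero of $1/\fa$ at that point, and $1/\fa$ is bounded and holomorphic in $-2\le\Im s\le-\frac12$. By the Paley--Wiener theorem, the radial part of $\zeta$ also lies in $\dot X_{-1-2\mu}$.

Finally, \eqref{m2} gives $w\|M_{0}^{-1}g\|\lesssim\|\Pi g\|+w^{\delta}\|g\|$ pointwise in $q$. Both terms have finite $X_{-1-2\mu}$-norm.
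\end{proof}

The functions $f_{j}$ correspond to zero-energy bound states of $H(0)$. The next lemma will show that they produce no additional roots.

\begin{lemma}\label{L:zero}
Assume $N\ge1$, and put $\varepsilon:=|\alpha|+|\rho|^{1+\mu}$. For $\rho\in\mathcal{S}$ we have $\|B_{\rho}f_{j}\|_{-\mu}\lesssim\varepsilon$. Furthermore, the matrix $\mathbf{D}:=(\langle f_{i},B_{\rho}f_{j}\rangle)_{i,j=1}^{N}$ is invertible, and $\varepsilon^{2}\|\mathbf{D}^{-1}\|\lesssim|\rho|^{2\mu}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:zero}]
By \eqref{e2} and \eqref{m3},
\[
\|(B_{\rho}-B_{0})f_{j}\|_{-\mu}\lesssim\varepsilon\|w^{-\mu}f_{j}\|_{-\mu}=\varepsilon\|wf_{j}\|_{-1-2\mu},
\]
which is the first claim.

Let $f\ne0$ be a real combination of the $f_{j}$. Then $f\in X_{0}$, so $\psi:=-H_{0}^{-1}Jf$ lies in $H^{2}$ by \eqref{free}. The equation $B_{0}f=0$ gives $f=Uv\psi$. Hence $\psi\ne0$, $H(0)\psi=0$ and $\langle f,Uf\rangle=-\frac13\|\nabla\psi\|_{L^{2}}^{2}$. By the resolvent identity,
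\[
\langle f,B_{\rho}f\rangle=\langle f,(B_{\rho}-B_{0})f\rangle
=\frac{\alpha}{3c_{V}}\|\nabla\psi\|_{L^{2}}^{2}-\frac{\kappa^{2}}{3}\int_{\R^{6}}\overline{\psi}\,H_{0}(H_{0}+\kappa^{2})^{-1}\psi .
\]
The last integral tends to $\|\psi\|_{L^{2}}^{2}$ as $\rho\to0$ in $\mathcal{S}$. Thus $\mathbf{D}=\rho^{d}(\mathbf{D}_{0}+o(1))$ with a definite matrix $\mathbf{D}_{0}$, where $d=1$ if $\gamma\ne\frac{\pi}{2}$ and $d=2$ if $\gamma=\frac{\pi}{2}$. In both cases $\varepsilon^{2}|\rho|^{-d}\lesssim|\rho|^{2\mu}$.
\end{proof}

The phase $\Theta(\gamma)$ comes from the operator $S_{1}$.

\begin{lemma}\label{L:IR}
There exist a Gaussian $b(q)=e^{-\tau|q|^{2}}$ and real numbers $c_{\gamma}\ne0$ and $\Theta(\gamma)$ such that the following hold:
\begin{enumerate}
\item
The map $(g,\sigma)\mapsto(1-S_{1})g+\sigma b$ is an isomorphism from $\dot X_{\mu}\times\C$ to $\dot X_{\mu}$.
\item
For $\theta\in\R$ there is $z_{\theta}$, uniformly bounded in $\dot X_{\mu}\cap\dot X_{2\mu}$, with
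\begin{equation}\label{z}
(1-S_{1})z_{\theta}+c_{\gamma}\sin(\theta-\Theta(\gamma))\,b=(S_{1}-S_{0})\Omega_{\theta}.
\end{equation}
\item
$\Theta(\gamma)$ depends only on $\gamma$, and $\Theta(\frac{\pi}{2})=s_{0}\log2$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:IR}]
It suffices to consider scalar functions. Here $\alpha=\cos\gamma<\kappa=\sin\gamma$. With $\xi:=g/(k-\alpha)$, the equation $g=S_{1}g$ is the Skorniakov--Ter-Martirosian equation
\begin{equation}\label{STM}
(k-\alpha)\xi(q)=\frac{2}{\sqrt3\,\pi^{2}}\int\frac{\xi(q')}{Q_{1}(q,q')}\,dq' .
\end{equation}
In the first two steps we show that it has no nontrivial solution with $g\in\dot X_{\mu}$. By rotation invariance, the radial and nonradial parts can be treated separately.

\noindent
{\bf Step 1.}~Suppose that $\xi$ has vanishing spherical means. Then we may replace $1/Q_{1}$ by $1/Q_{1}-1/D$ in \eqref{STM}, where $D:=|q|^{2}+|q'|^{2}+\frac34\kappa^{2}$. By \eqref{angle} and $|q|(k+\kappa)\le2|q|^{2}+\kappa^{2}$,
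\[
\frac{2}{\sqrt3\,\pi^{2}}\int\Big|\frac{1}{Q_{1}}-\frac1D\Big|\frac{dq'}{|q'|^{2}}
\le\frac{16}{3\sqrt3\,\pi}\,\frac{|q|}{2|q|^{2}+\frac32\kappa^{2}}
\le\frac{16}{3\sqrt3\,\pi}\,\frac{k-\kappa}{|q|^{2}} .
\]
We multiply \eqref{STM} by $\overline{\xi}$ and apply the Schur test with the weight $|q|^{-2}$. This gives
\[
\int(k-\alpha)|\xi|^{2}\,dq\le\frac{16}{3\sqrt3\,\pi}\int(k-\kappa)|\xi|^{2}\,dq<\infty .
\]
Since $16<3\sqrt3\,\pi$ and $\alpha<\kappa$, we obtain $\xi=0$.

\noindent
{\bf Step 2.}~Suppose that $\xi$ is radial, and put $\phi:=|q|k\xi$. If $\kappa>0$, we substitute $|q|=\kappa\sinh t$, as in \cite{GME}, and extend $\phi$ to an odd function of $t$. If $\kappa=0$, we substitute $|q|=e^{t}$. By \eqref{G} and \eqref{sinh}, in both cases \eqref{STM} becomes
\begin{equation}\label{ode}
\fa(-i\partial_{t})\phi=W\phi,\qquad W:=\alpha/k .
\end{equation}
Here $W<1$ on $\R$ and $|W|\lesssim e^{-t}$ for $t>0$. Both $\phi$ and $W\phi$ lie in $e^{-\mu t}L^{2}$.

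If $\phi\in e^{-\nu t}L^{2}$ with $\nu\ge\mu$, then $W\phi\in e^{-\nu't}L^{2}$ for $\mu\le\nu'\le\nu+1$. Since $1/\fa$ is bounded and holomorphic in $\mu\le\Im s\le2$, two applications of the Paley--Wiener theorem give $\phi,W\phi\in e^{-2t}L^{2}$. On the line $\Im s=2$ we have $\Re\fa>1$ by Lemma \ref{L:symbol}. Parseval's identity therefore yields
\[
\int e^{4t}|\phi|^{2}\,dt\le\int We^{4t}|\phi|^{2}\,dt ,
\]
which forces $\phi=0$.

\noindent
{\bf Step 3.}~By \eqref{kern}, the kernel of $S_{1}-S_{0}\ind_{\B^{c}}$ is $O(e^{-|t-t'|-|t'|})$ in logarithmic variables. This operator is Hilbert--Schmidt on $\dot X_{\mu}$, and so is $\ind_{\B}S_{0}\ind_{\B^{c}}$. By Lemma \ref{L:bulk} and the injectivity just proved, $1-S_{1}$ is Fredholm of index $-1$.

The annihilator of its range consists of the solutions $\xi$ of \eqref{STM} with $|q|\xi\in\dot X_{-\mu}$. By \eqref{STM} itself, this condition is equivalent to $(k-\alpha)\xi\in\dot X_{-\mu}$. Hence
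\begin{equation}\label{one}
\dim\ker(1-S_{1})|_{\dot X_{-\mu}}=1 .
\end{equation}
The annihilator is one-dimensional and rotation invariant, so it is spanned by a radial function $\xi$. Since the Laplace transform is injective, $\int\xi e^{-\tau|q|^{2}}dq\ne0$ for some $\tau>0$. This proves the first claim.

\noindent
{\bf Step 4.}~By \eqref{e4}, $(S_{1}-S_{0})\Omega_{\theta}\in\dot X_{\nu}$ for $0<\nu<1$. Hence there are unique $z_{\theta}\in\dot X_{\mu}$ and $\Lambda(\theta)\in\R$ with
\[
(1-S_{1})z_{\theta}+\Lambda(\theta)b=(S_{1}-S_{0})\Omega_{\theta}.
\]
Both depend linearly on $(\cos\theta,\sin\theta)$. By \eqref{e4} we have $(1-S_{0})z_{\theta}\in\dot X_{2\mu}$, so that $z_{\theta}\in\dot X_{2\mu}$ by Lemma \ref{L:bulk}.

If $\Lambda(\theta)=0$, then $g:=\Omega_{\theta}+z_{\theta}$ solves $g=S_{1}g$. Since $wg\in\dot X_{-\mu}$, the first bound in \eqref{kern} gives $g\in\dot X_{-\mu}$. If $\Lambda$ vanished identically, we would obtain two independent solutions, contrary to \eqref{one}. Hence $\Lambda(\theta)=c_{\gamma}\sin(\theta-\Theta(\gamma))$ with $c_{\gamma}\ne0$.

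Thus $\Theta(\gamma)$ is, modulo $\pi$, the phase at infinity of the solution in \eqref{one}. That solution also lies in $\dot X_{-\mu'}$ for $0<\mu'<\mu$, so the phase does not depend on $\mu$. For $\gamma=\frac{\pi}{2}$, \eqref{ode} shows that the solution is $|q|^{-1}\sin(s_{0}\operatorname{arsinh}|q|)$, whose phase is $s_{0}\log2$.
\end{proof}

\subsection{Uniform invertibility}

Choose real functions $l_{0},\dots,l_{N}$ and $b_{1},\dots,b_{N}$ in $L^{2}(\R^{3};\fh)$, vanishing near $q=0$, with $\langle l_{i},g_{j}\rangle=\delta_{ij}$ and $\langle f_{i},b_{j}\rangle=\delta_{ij}$. Put
\[
\ell(g):=(\langle l_{j},g\rangle)_{j=0}^{N},\qquad b_{0}(q):=\rho^{-1-\mu}e^{-\tau|q|^{2}/\rho^{2}},
\]
and define an operator on $X_{\mu}\times\C^{N+1}$ by
\[
\mathbf{A}_{\rho}(g,\sigma):=\Big((1-T_{\rho})g+\sum_{j=0}^{N}\sigma_{j}b_{j},\ \ell(g)\Big).
\]

\begin{lemma}\label{L:inv}
If $\rho_{*}$ and $\vartheta$ are small, then $\mathbf{A}_{\rho}$ is invertible for $\rho\in\mathcal{S}$, and $\|\mathbf{A}_{\rho}^{-1}\|\lesssim1$.
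\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:inv}]
The family $\mathbf{A}_{\rho}$ is bounded and holomorphic, so $\|\rho\,\partial_{\rho}\mathbf{A}_{\rho}\|\lesssim1$ on a smaller sector. It therefore suffices to treat real $\rho$. Since $\mathbf{A}_{\rho}-1$ is compact, we only need an a priori estimate.

Let $\mathbf{A}_{\rho}(g,\sigma)=(h,\beta)$ and $Z:=\|g\|_{\mu}+|\sigma|$. Let $\chi$ equal $0$ for $|q|\le\rho^{2/3}$, equal $1$ for $|q|\ge\rho^{1/3}$, and be affine in $\log|q|$ in between. By Proposition \ref{P:est}, the functions $[T_{\rho},\chi]g$ and $(T_{\rho}-T_{0})\chi g$ are $o(1)Z$ in $X_{\mu}$ as $\rho\to0$. Since
\[
\|(1-\chi)g\|_{\mu+\delta}\le\rho^{\delta/3}Z,
\]
the same holds for $R_{\rho}(1-\chi)g$ in $X_{\mu}$ and for $\ind_{\B^{c}}S_{\rho}(1-\chi)g$ in $\dot X_{\mu}$. Moreover, $\chi b_{0}\to0$ in both spaces. For small $\rho$ we have $\chi b_{j}=b_{j}$ for $j\ge1$, and $\ell(\chi g)=\beta$.

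Multiplying the equation by $\chi$ and by $1-\chi$, we obtain
\begin{align*}
(1-T_{0})\chi g+\sum_{j=1}^{N}\sigma_{j}b_{j}&=\chi h+o(1)Z&&\mbox{in $X_{\mu}$},\\
(1-S_{\rho})(1-\chi)g+\sigma_{0}b_{0}&=(1-\chi)h+o(1)Z&&\mbox{in $\dot X_{\mu}$}.
\end{align*}
By Lemma \ref{L:UV}, the first line and $\ell(\chi g)=\beta$ control $\chi g$ and $\sigma_{1},\dots,\sigma_{N}$. By Lemma \ref{L:IR} and scaling, the second line controls $(1-\chi)g$ and $\sigma_{0}$. Hence $Z\lesssim\|h\|_{\mu}+|\beta|+o(1)Z$, which is the required estimate.
\end{proof}

\subsection{Proof of Proposition \ref{P:scalar}}\label{S:scalar}

\begin{proof}[Proof of Proposition \ref{P:scalar}]
{\bf Step 1.}~We reduce the problem to a matrix. Put $u_{0}:=g_{0}$, and $u_{j}:=M_{\rho}f_{j}$ for $j\ge1$. By Lemma \ref{L:inv}, there are unique $r_{j}\in X_{\mu}$ and $E_{ij}\in\C$ with
\begin{equation}\label{E}
(1-T_{\rho})(u_{j}+r_{j})+\sum_{i=0}^{N}E_{ij}b_{i}=0,\qquad\ell(r_{j})=0 .
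\end{equation}
They are holomorphic in $\rho$, and real for real $\rho$.

By \eqref{m3}, $\langle l_{i},u_{j}\rangle\to\delta_{ij}$ as $\rho\to0$. Thus every $g\in X_{\mu}$ is uniquely of the form $\sum_{j}\beta_{j}u_{j}+r$ with $\ell(r)=0$. By the injectivity of $\mathbf{A}_{\rho}$, we have $g=T_{\rho}g$ if and only if $r=\sum_{j}\beta_{j}r_{j}$ and $E\beta=0$. Hence the kernels of $1-T_{\rho}$ and of the matrix $E=(E_{ij})$ have the same dimension.

\noindent
{\bf Step 2.}~We eliminate the indices $1,\dots,N$. By \eqref{e3} and Lemma \ref{L:UV},
\[
\|(1-T_{\rho})u_{0}\|_{\mu}=\|(T_{\rho}-T_{0})g_{0}\|_{\mu}\lesssim|\rho|^{\mu}.
\]
For $j\ge1$ we have $(1-T_{\rho})u_{j}=B_{\rho}f_{j}$. Lemmas \ref{L:zero} and \ref{L:inv} therefore give
\[
\|r_{0}\|_{\mu}+|E_{00}|\lesssim|\rho|^{\mu},\qquad\|r_{j}\|_{\mu}+|E_{0j}|\lesssim\varepsilon\quad(j\ge1).
\]
Pairing \eqref{E} with $f_{i}$ and using the symmetry of $B_{\rho}$, we find
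\[
E_{ij}=-\langle B_{\rho}f_{i},M_{\rho}^{-1}(u_{j}+r_{j})\rangle-E_{0j}\langle f_{i},b_{0}\rangle\qquad(i\ge1).
\]
By Lemma \ref{L:zero} and \eqref{m1}, $|\langle B_{\rho}f_{i},M_{\rho}^{-1}g\rangle|\lesssim\varepsilon\|g\|_{\mu}$. Moreover,
\[
|\langle f_{i},b_{0}\rangle|\le\|wf_{i}\|_{-1-2\mu}\|b_{0}\|_{1+2\mu}\lesssim|\rho|^{1+\mu}\le\varepsilon .
\]
Hence $E_{i0}=O(\varepsilon)$ for $i\ge1$, and $E':=(E_{ij})_{i,j\ge1}=-\mathbf{D}+O(\varepsilon^{2})$. By Lemma \ref{L:zero}, $E'$ is invertible, and
\begin{equation}\label{schur}
F(\rho):=\rho^{-\mu}\Big(E_{00}-\sum_{i,j\ge1}E_{0i}(E'^{-1})_{ij}E_{j0}\Big)=\rho^{-\mu}E_{00}+O(|\rho|^{\mu}).
\end{equation}
The sum is absent if $N=0$. The function $F$ is bounded and holomorphic. The kernel of $E$ is one-dimensional where $F=0$ and trivial elsewhere.

\noindent
{\bf Step 3.}~We compute $E_{00}$ for real $\rho$. Put
\begin{gather*}
\theta:=s_{0}\log\rho+\theta_{V},\qquad\Lambda:=c_{\gamma}\sin(\theta-\Theta(\gamma)),\\
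z:=\rho^{-1}z_{\theta}(\cdot/\rho),\qquad\Omega:=\Omega_{\theta_{V}}=\rho^{-1}\Omega_{\theta}(\cdot/\rho).
\end{gather*}
Rescaling \eqref{z}, we obtain
\begin{equation}\label{a1}
(1-S_{\rho})z+\rho^{\mu}\Lambda b_{0}=(S_{\rho}-S_{0})\Omega,\qquad\|z\|_{\dot X_{2\mu}}\lesssim\rho^{2\mu}.
\end{equation}
Since $g_{0}=T_{0}g_{0}$, we have
\[
\begin{split}
(1-T_{\rho})g_{0}+\ind_{\B}(S_{\rho}-S_{0})\Omega
={}&-(T_{\rho}-T_{0})(g_{0}-\ind_{\B}\Omega)-(R_{\rho}-R_{0})\ind_{\B}\Omega\\
&+\ind_{\B}(S_{\rho}-S_{0})\ind_{\B^{c}}\Omega .
\end{split}
\]
The three terms on the right are $O(\rho^{2\mu})$ in $X_{\mu}$, by \eqref{e3}, \eqref{e6} and \eqref{e4}, respectively. Next,
\[
(1-T_{\rho})\ind_{\B}z-\ind_{\B}(1-S_{\rho})z=-R_{\rho}\ind_{\B}z+\ind_{\B}S_{\rho}\ind_{\B^{c}}z .
\]
This is also $O(\rho^{2\mu})$ in $X_{\mu}$, by \eqref{e5} and $\|\ind_{\B^{c}}z\|_{\dot X_{\mu}}\le\|z\|_{\dot X_{2\mu}}$. Finally, $\ind_{\B^{c}}b_{0}$ is exponentially small, and $\ell(\ind_{\B}z)=O(\rho^{2\mu})$ because the $l_{j}$ vanish near the origin.

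Combining these estimates with \eqref{a1}, we arrive at
\[
\mathbf{A}_{\rho}\big(\ind_{\B}z,\ (\rho^{\mu}\Lambda,0,\dots,0)\big)=\big(-(1-T_{\rho})g_{0},\ 0\big)+O(\rho^{2\mu}).
\]
We compare this with \eqref{E} for $j=0$. Lemma \ref{L:inv} gives $E_{00}=\rho^{\mu}\Lambda+O(\rho^{2\mu})$, and \eqref{F} follows from \eqref{schur}.
\end{proof}

\appendix

\section{Elementary computations}

\begin{lemma}\label{L:symbol}
In the strip $|\Im s|\le2$, the function $\fa$ has simple poles at $\pm i$, simple zeros at two real points $\pm s_{0}$, and no other poles or zeros. It tends to $1$ as $|\Re s|\to\infty$, and $\Re\fa>1$ on the lines $\Im s=\pm2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:symbol}]
The claims on the poles and on the limit are clear from \eqref{symbol}. For real $r$,
\[
\Re\fa(r\pm2i)=1+\frac{8}{\sqrt3}\,\frac{\frac{r}{2}\sinh(\pi r/6)+\sqrt3\cosh(\pi r/6)}{(r^{2}+4)\cosh(\pi r/2)}>1 .
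\]
By the argument principle, $\fa$ has as many zeros as poles in the strip, namely two. They are real and distinct because $\fa$ is even and $\fa(0)=1-\frac{4\pi}{3\sqrt3}<0$.
\end{proof}

\begin{lemma}
Put $G(t):=\int_{-1}^{1}\frac{dc}{2\cosh t+c}=\log\frac{2\cosh t+1}{2\cosh t-1}$. Then
\begin{align}
\label{G}
&\frac{4}{\sqrt3\,\pi}\,\hat G(s)=1-\fa(s)\qquad(|\Im s|<1),\\
\label{sinh}
&\log\frac{\sinh^{2}t+\sinh^{2}t'+\sinh t\sinh t'+\frac34}{\sinh^{2}t+\sinh^{2}t'-\sinh t\sinh t'+\frac34}=G(t-t')-G(t+t'),\\
\label{angle}
&2\pi\int_{-1}^{1}\Big|\frac{1}{D+Ac}-\frac1D\Big|\,dc\le\frac{8\pi A}{3D^{2}}\qquad(0\le A\le D/2).
\end{align}
\end{lemma}

\begin{proof}
For \eqref{G}, substitute $c=2\cos\omega$ with $\frac{\pi}{3}\le\omega\le\frac{2\pi}{3}$ and use
\[
\int_{\R}\frac{e^{-ist}\,dt}{2\cosh t+2\cos\omega}=\frac{\pi\sinh(s\omega)}{\sin\omega\,\sinh(\pi s)} .
\]
The identity \eqref{sinh} follows from
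\[
\sinh^{2}t+\sinh^{2}t'\pm\sinh t\sinh t'+\tfrac34=\big(\cosh(t+t')\mp\tfrac12\big)\big(\cosh(t-t')\pm\tfrac12\big).
\]
The left-hand side of \eqref{angle} equals $\frac{2\pi A}{D^{2}}\int_{0}^{1}\frac{2c\,dc}{1-(Ac/D)^{2}}$, and this integral is at most $\frac43$.
\end{proof}

\end{document}
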